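\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{Normal forms and the growth rate of steady two-dimensional dynamos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the kinematic dynamo problem for smooth steady mean-zero incompressible flows on the three-torus that do not depend on one of the coordinates. We show that for every such flow the growth rate at diffusivity $\eps$ is at most of order $\log\log\eps^{-1}/\log\eps^{-1}$, and that an open dense set of flows attains this order. For these flows the rate is computed up to $o(1/\log\eps^{-1})$. It is determined by the helicity along the two homoclinic loops of one saddle and by the interference between the loops. Both proofs use normal forms at the saddles.
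\end{abstract}

\maketitle

\section{Introduction}

A moving conductor can amplify a magnetic field. In kinematic dynamo theory the velocity is prescribed, and one asks how the exponential growth rate $\gamma(\eps)$ of the field behaves as the magnetic diffusivity $\eps$ tends to $0$, see~\cite{CG}. Steady flows that have three components but depend on only two coordinates have been basic examples since the work of Roberts~\cite{Roberts}. Their topological entropy is zero, so by a theorem of Klapper and Young~\cite{KY} the smooth ones are not fast dynamos: $\gamma(\eps)$ cannot stay bounded away from $0$. That theorem gives no rate.

The decay can be very slow. By a formal boundary layer analysis building on Childress~\cite{Childress}, Soward~\cite{Soward} found the rate $\log\log\eps^{-1}/\log\eps^{-1}$ for one of Roberts's cellular flows. This flow is very special: its separatrices form a square lattice, and its vertical velocity is proportional to the stream function. Courvoisier, Gilbert and Ponty~\cite{CGP} later observed numerically that flows with cat's eyes also have modes concentrated on separatrices, with wave numbers of about $\eps^{-1/2}$ and very slowly decaying growth rates. This leaves two questions. Can a smooth steady two-dimensional flow exceed the order found by Soward? Is a typical such flow a dynamo for all small $\eps$, and at what rate?

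The rigorous results known to us concern other situations. For smooth helical flows on circular cylinders, growth at rate $\eps^{1/3}$ was established by G\'erard-Varet and Rousset~\cite{GR} and, as a spectral instability, by Navarro-Fern\'andez and Villringer~\cite{NV}. The smooth steady fast dynamos of Coti Zelati, Sorella and Villringer~\cite{CSV} are chaotic. Niebel's fast dynamo~\cite{Niebel} has zero entropy but is only Lipschitz.

In this paper we answer both questions. The bound $\gamma(\eps)\le C\log\log\eps^{-1}/\log\eps^{-1}$ holds for every smooth flow of this kind, with no nondegeneracy assumption. For an open dense set of flows it is attained, and we find three terms of the asymptotics. No symmetry is assumed, and the vertical velocity is unrelated to the stream function. The role of the cellular geometry is taken by the integrals of helicity along two homoclinic loops, whose contributions interfere quasiperiodically in the wave number. The asymptotic formula does not cover flows with connections between different saddles, such as Roberts's.

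Our approach comes from the work of Almada Monter and Bakhtin~\cite{AB} on the exit of a diffusion from a resonant saddle. They remove the nonresonant terms by a change of coordinates, show that the resonant ones do not affect the passage near the saddle, and combine this with Gaussian approximations along the invariant manifolds. The saddles of an incompressible planar flow are always resonant. We apply their scheme to the magnetic field, extending the normal form to the vertical velocity. The boundary layer variables and the amplification of flux near a stagnation point go back to~\cite{Childress},\cite{Soward}. The passage to scalar unknowns is modelled on Zeldovich's antidynamo theorem~\cite{Z}. Bounding $\gamma$ by the expected stretching of a random flow is the starting point of~\cite{KY}, and the anisotropic norm that we use for this is related to the rescaling in~\cite{BG}.

Section~\ref{sec:setting} describes the setting. Section~\ref{sec:main} states the results and reduces the asymptotic formula to a dispersion relation. The normal form is constructed in Section~\ref{sec:nf}, and the universal bound is proved in Section~\ref{sec:universal}. In Section~\ref{sec:disp} we derive the dispersion relation from three lemmas, which are proved in Sections~\ref{sec:layer}--\ref{sec:saddle}.

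\section{Setting}\label{sec:setting}

Let $\T=\R/2\pi\Z$. For $a,b\in\mathbb C^2$ we write $a\cdot b=a_1b_1+a_2b_2$, $a\times b=a_1b_2-a_2b_1$ and $a^\perp=(a_2,-a_1)$. For a planar field, $\curl v=\nabla\times v$. Given real $\psi,w\in C^\infty(\T^2)$, consider the velocity field
\[
U(x,z)=(u(x),w(x)),\qquad u=(\nabla\psi)^\perp,\qquad (x,z)\in\T^2\times\T .
\]
We write $\psi''$ for the Hessian and $Du$ for the Jacobian matrix, so that $Du\,v=(\psi''v)^\perp$. The magnetic field solves
\begin{equation}\label{eq:ind}
\partial_tB+(U\cdot\nabla)B-(B\cdot\nabla)U=\eps\Delta B,\qquad \dv B=0 .
\end{equation}
For $k\in\Z$, let $\gamma(\eps,k)$ be the largest value of $\Re p$ among nonzero solutions of the form $e^{pt+ikz}(v(x),B_3(x))$. The exponential growth rate of the analytic semigroup defined by~\eqref{eq:ind} is $\gamma(\eps)=\max_k\gamma(\eps,k)$. The horizontal part $v$ satisfies the closed equation
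\begin{equation}\label{eq:eig}
\cD v=Du\,v,\qquad \cD=p+\eps k^2+ikw+u\cdot\nabla-\eps\Delta ,
\end{equation}
and $\cD B_3=v\cdot\nabla w$. If $\Re p>0$, then $v=0$ forces $B_3=0$. Conversely, for $k\ne0$ every solution of~\eqref{eq:eig} gives a mode, with $B_3=ik^{-1}\dv v$. We call $p$ an eigenvalue if~\eqref{eq:eig} has a nonzero solution. By the energy identity, eigenvalues satisfy $\Re p+\eps k^2\le\|Du\|_\infty$.

A saddle is a critical point $S$ of $\psi$ with $\det\psi''(S)<0$. Its exponent is $\lambda_S=|\det\psi''(S)|^{1/2}$. The asymptotic formula requires two conditions. The first is:

\smallskip
(A) $\psi$ is a Morse function, and each of $\psi$ and $w$ takes different values at different saddles.
\smallskip

Under (A), the separatrices of a saddle $S$ form two homoclinic loops, labelled $j=1,2$. Integrating along loop $j$ with respect to the time of the flow of $u$, we set
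\begin{gather*}
\Gamma_j=\int|u|^2dt,\qquad Z_j=\int(w-w(S))\,dt,\\
\cH_j=\int\bigl(\nabla\psi\cdot\nabla w-(w-w(S))\Delta\psi\bigr)dt .
\end{gather*}
The integrands decay exponentially. The number $\Gamma_j$ is the circulation of $u$. In the frame moving vertically with $S$, $Z_j$ is the vertical displacement along the loop and $\cH_j$ is the integral of the helicity density $U\cdot\curl U$. We define
\[
\mu_S(k)=\sum_{j=1,2}\frac{\cH_je^{-ikZ_j}}{\sqrt{4\pi\Gamma_j}},\qquad m_S=\sup_{k\in\Z}|\mu_S(k)|,\qquad d_S=1+|\alpha_S|^2,
\]
where $\alpha_S\in\R^2$ solves $Du(S)^\top\alpha_S=\nabla w(S)$. The second condition is:

\smallskip
(B) exactly one saddle $S_*$ has the largest exponent, and $m_{S_*}>0$.
\smallskip

Conditions (A) and (B) hold on an open dense set of pairs $(\psi,w)$ in $C^\infty$. Indeed, a Morse function on $\T^2$ always has saddles, and the conditions on values and exponents are open and dense. The number $\mu_{S_*}(0)$ is continuous in $(\psi,w)$, linear in $w$, and positive for $w=\psi$, when $\cH_j=\Gamma_j$. So it is nonzero on an open dense set.

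Throughout, $\eps$ is small and
\[
h=\sqrt\eps,\qquad T=\log h^{-1},\qquad \ell=2T=\log\eps^{-1},\qquad \beta=kh .
\]
Positive constants $c,C$ may depend on the flow. We write $a\lesssim b$ if $a\le T^Cb$ for some $C$. We fix a smooth even function $\chi_0$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:universal}
For every $\psi\in C^\infty(\T^2)$ there are $C,\eps_0>0$ such that, for all $w\in C^\infty(\T^2)$ and $\eps<\eps_0$,
\[
\gamma(\eps)\le C\,\frac{\log\ell}{\ell}.
\]
\end{theorem}

\begin{theorem}\label{thm:generic}
Assume {\rm(A)} and {\rm(B)}, and let $\lambda,\mu,m,d$ refer to $S_*$. Then, as $\eps\to0$,
\begin{equation}\label{eq:main}
\gamma(\eps)=\frac{\lambda}{\ell}\Bigl(\log\ell-2\log\log\ell+\log\frac{m^2}{\lambda d}-1+o(1)\Bigr).
\end{equation}
Put $X=d\,\eps k^2\ell/\lambda$. The wave numbers attaining $\gamma(\eps)$ satisfy $X\to1$ and $|\mu(k)|\to m$. If $k=k_\eps$ is such that $c\le X\le C$ and $|\mu(k)|\ge c$, then
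\begin{equation}\label{eq:maink}
\gamma(\eps,k)=\frac{\lambda}{\ell}\Bigl(\log\ell-2\log\log\ell+\log\frac{|\mu(k)|^2X}{\lambda d}-X+o(1)\Bigr).
\end{equation}
\end{theorem}

Theorem~\ref{thm:generic} follows from a dispersion relation. For a saddle $S$, put
\[
q_S=p+ikw(S)+d_S\beta^2,\qquad Q_S=q_ST/\lambda_S .
\]

\begin{theorem}\label{thm:disp}
Assume {\rm(A)}. Let $\eps\to0$ along a sequence, and let $k=k_\eps$.

{\rm(a)} If $p=p_\eps$ are eigenvalues with $T\Re p\to\infty$, then there is a saddle $S$ such that, along a subsequence,
\[
|Q_Se^{Q_S}|\le\bigl(|\mu_S(k)|+o(1)\bigr)|\beta|T/\lambda_S .
\]

{\rm(b)} Let $S$ be a saddle, $c\le\beta^2T\le C$ and $|\mu_S(k)|\ge c$. Then there are eigenvalues with $Q_S=Q_0+o(1)$, where
\[
Q_0e^{Q_0}=-is_0\,\mu_S(k)\beta T/\lambda_S,\qquad \Re Q_0>0,\quad|\Im Q_0|\le\pi,
\]
and the sign $s_0=\pm1$ depends only on $S$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
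Let $\mathsf W$ be the inverse of $t\mapsto te^t$ on $[0,\infty)$. As $y\to\infty$, we have $\mathsf W(y)=\log y-\log\log y+o(1)$ and $y\mathsf W'(y)\to1$. Part (b) for $S_*$ gives $\Re Q_0=\mathsf W(|\mu(k)\beta|T/\lambda)+o(1)$, which is the lower bound in~\eqref{eq:maink}. The sequence $\mu(k)$ is almost periodic, so for every $\varsigma>0$ the integers with $|\mu(k)|>m-\varsigma$ have bounded gaps. We can therefore arrange $X\to1$ and $|\mu(k)|\to m$. This gives the lower bound in~\eqref{eq:main}, that is,
\begin{equation}\label{eq:lower}
\ell\gamma(\eps)/\lambda\ge2\mathsf W(y_*)-1+o(1),\qquad y_*=m\sqrt{T/(2\lambda d)} .
\end{equation}

Now let $p$ attain $\gamma(\eps)$, or attain $\gamma(\eps,k)$ with $k$ as in~\eqref{eq:maink}. Then $T\Re p\ge(\lambda/2+o(1))\log T$, so (a) applies to every subsequence. It gives
\[
T\Re p/\lambda_S\le\mathsf W(C|\beta|T)-c\beta^2T\le\tfrac12\log T+C,
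\]
and hence $S=S_*$. Using (a) again, we get
\[
\ell\Re p/\lambda\le2\mathsf W(y)-X,\qquad y=y_*\sqrt X\,\bigl(|\mu(k)|/m+o(1)\bigr).
\]
This proves~\eqref{eq:maink}. If $p$ attains $\gamma(\eps)$, comparison with~\eqref{eq:lower} shows that $y\to\infty$ and $(1+o(1))\log(y^2/y_*^2)-X+1\ge o(1)$. The function $\log X-X+1$ has its unique maximum, $0$, at $X=1$. So $X\to1$ and $|\mu(k)|\to m$, and~\eqref{eq:main} follows.
\end{proof}

The proof of Theorem~\ref{thm:disp} has three parts: (i) localization in a thin layer around the separatrices; (ii) propagation along a loop; (iii) passage near the saddle.

\section{Simplifying change of coordinates}\label{sec:nf}

When working near a saddle $S$ we subtract constants so that $\psi(S)=w(S)=0$. This only shifts $\Im p$ and does not change $q_S$. We start with a form of the Morse lemma that is uniform over weak saddles.

\begin{lemma}\label{lem:morse}
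There is $C$ such that, on the ball of radius $T^{-C}$ around any saddle with $\lambda_S\ge1/T$, there are coordinates $(y_1,y_2)$ in which $\psi=y_1y_2$ and the flow of $u$ is
\begin{equation}\label{eq:nf}
\dot y_1=\Lambda y_1,\qquad\dot y_2=-\Lambda y_2,\qquad\Lambda(S)=\lambda_S .
\end{equation}
The derivatives up to order three of the coordinate map and of its inverse are $\lesssim1$, uniformly in $S$. At $S$, the quadratic form $dy_1^2+dy_2^2$ has the matrix $((\psi'')^2)^{1/2}$.
\end{lemma}

\begin{proof}
After a translation and a rotation, $2\psi=x\cdot\mathsf A(x)x$ with $\mathsf A$ smooth and symmetric, $\mathsf A(0)=\diag(a,-b)$ and $cT^{-2}\le a,b\le C$. Then $2\psi=Y_1^2-Y_2^2$, where
\[
Y_1=\sqrt{\mathsf A_{11}}\,(x_1+\mathsf A_{12}x_2/\mathsf A_{11}),\qquad Y_2=\sqrt{-\det\mathsf A/\mathsf A_{11}}\;x_2 .
\]
Take $y_{1,2}=(Y_1\mp Y_2)/\sqrt2$, and let $\Lambda$ be the Jacobian determinant of $y$.
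\end{proof}

For a fixed saddle we also remove the nonresonant terms, both from $\Lambda$ and from $w$. The first step gives the form $\dot y_1=\lambda_Sy_1+O(y_1^2y_2)$, $\dot y_2=-\lambda_Sy_2+O(y_1y_2^2)$ used in~\cite{AB}. The second amounts to replacing $z$ by $z-\Theta$.

\begin{lemma}\label{lem:nf}
Assume {\rm(A)}. In a fixed neighborhood of a saddle $S$ there are smooth coordinates with $\psi=y_1y_2$ in which~\eqref{eq:nf} holds with $\Lambda=\lambda_S+O(\psi)$. In a neighborhood of the two loops,
\[
w=u\cdot\alpha+\psi\,\omega,\qquad\alpha=\nabla\Theta,\qquad\alpha(S)=\alpha_S,
\]
where $\alpha,\omega$ are smooth, and the multivalued function $\Theta$ gains $Z_j$ along loop $j$.
\end{lemma}

\begin{proof}
For a fixed saddle the preceding construction works in a fixed neighborhood. If $F$ is smooth there and $F(S)=0$, put
\[
\Theta_F(y)=\int_0^{y_1}\frac{F(s,0)}{s\Lambda(s,0)}\,ds-\int_0^{y_2}\frac{F(0,s)}{s\Lambda(0,s)}\,ds .
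\]
Then $F-u\cdot\nabla\Theta_F$ vanishes on both axes, so it is $\psi$ times a smooth function. For $F=\Lambda-\lambda_S$, the coordinates $(y_1e^{-\Theta_F},y_2e^{\Theta_F})$ have the required property.

Next, continue $\Theta_w$ along loop $j$ by $\dot\Theta=w$. It returns as $\Theta_w+Z_j$. By a partition of unity, extend it to a neighborhood of the loop so that it equals $\Theta_w$ near the beginning and $\Theta_w+Z_j$ near the end. Then $w-u\cdot\nabla\Theta$ vanishes on the loops and is divisible by $\psi$. Differentiation at $S$ gives $\alpha(S)=\alpha_S$.
\end{proof}

\section{Proof of Theorem~\ref{thm:universal}}\label{sec:universal}

On $\T^2\times\R^2$ consider
\[
\cL=u\cdot\nabla_x+(Du\,v)\cdot\nabla_v,\qquad\cG=\cL+h^2\Delta_x .
\]
The operator $\cG$ generates the process $dX_t=u(X_t)dt+\sqrt2h\,dW_t$, $\dot v_t=Du(X_t)v_t$. We shall construct a Lyapunov function for it that is homogeneous of degree one in $v$. We use two large constants, first $A$ and then $A'$. In this section the exponents hidden in $\lesssim$ depend on neither. Put
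\[
\eta=hT^A,\qquad\gamma_0=A'\log T/T,\qquad g=\bigl((\psi'')^2+T^{-8}\bigr)^{1/2} .
\]
Write $g(v)=v\cdot gv$, $v_\psi=v\cdot\nabla\psi$ and $D_\eta=g(u)+\eta$, and define
\[
Mv=\bigl(v_\psi,\ \eta D_\eta^{-1/2}g^{1/2}v\bigr),\qquad H(x,v)=|Mv|^2 .
\]

\begin{lemma}\label{lem:H}
{\rm(a)} $\eta|v|\lesssim|Mv|\lesssim D_\eta^{1/2}|v|$, and $|(\partial_x^lM)v|\lesssim\eta^{-l}|Mv|$ for $l=1,2$.

{\rm(b)} $|\cL H|\lesssim\eta D_\eta^{-1}H$.

{\rm(c)} Where $|u|\le h^{2/5}$, we have $\cL H\le(4|\det\psi''|^{1/2}+CT^{-2})H$. If also $\det\psi''\ge T^{-2}$, then $\cL H\le CT^{-4}H$.
\end{lemma}

\begin{proof}
The matrices $g^{\pm1/2}$ and their derivatives are $\lesssim1$. So $|\partial M|\lesssim1$ and $|\partial^2M|\lesssim\eta^{-1/2}$, and (a) follows. Let $\mathsf s(v)=\cL[g(v)]/g(v)$. Since $\cL v_\psi=0$ and $u$ solves the linearized equation along its own trajectories,
\begin{equation}\label{eq:LH}
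\cL H=\frac{\eta^2g(v)}{D_\eta}\Bigl(\mathsf s(v)-\mathsf s(u)\frac{g(u)}{D_\eta}\Bigr).
\end{equation}
The bracket equals $(\mathsf s(v)-\mathsf s(u))g(u)/D_\eta+\mathsf s(v)\eta/D_\eta$. Also $|\mathsf s(v)-\mathsf s(u)|\lesssim|v_\psi|/(|u||v|)$, since this ratio is the sine of the angle between $u$ and $v$. Hence
\[
|\cL H|\lesssim\frac{\eta}{D_\eta}\Bigl(|v_\psi|\,\frac{\eta|v|}{D_\eta^{1/2}}+\frac{\eta^2|v|^2}{D_\eta}\Bigr),
\]
which gives (b). For (c), rotate so that $\psi''=\diag(a,b)$ and $g=\diag(a',b')$ at the given point. Up to a term $\lesssim h^{2/5}$ coming from $u\cdot\nabla g$, we have $\sup|\mathsf s|=\sqrt{a'b'}\,|a/a'-b/b'|$. Here $a'b'\le|ab|+CT^{-4}$. If $ab\ge T^{-2}$, then $|a|,|b|\ge cT^{-2}$ and $|a/a'-b/b'|\le CT^{-4}$. Finally, $\cL H\le2H\sup|\mathsf s|$ by~\eqref{eq:LH}.
\end{proof}

Let $N_0=\sqrt H$. By (a), $h^2|\Delta_xN_0|\le T^{-2}N_0$ for large $A$. Call a saddle \emph{strong} if $\lambda_S\ge\gamma_0$. Its \emph{core} is the set of points of its chart from Lemma~\ref{lem:morse} where $|u|\le h^{2/5}$. By the inverse function theorem, any point with $|u|\le h^{2/5}$ and $\det\psi''\le-4\gamma_0^2$ lies in such a core. So (b) and (c) give
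\begin{equation}\label{eq:outside}
\cL N_0\le5\gamma_0N_0\quad\text{outside the cores}.
\end{equation}

We now add a correction near each strong saddle $S$. Let $\lambda=\lambda_S$ and $\vartheta=\gamma_0/(2\lambda)\le1/2$, so that
\begin{equation}\label{eq:gain}
h^{\vartheta}\le T^{-cA'} .
\end{equation}
Let $\varsigma^2=h^2|\nabla y_1(S)|^2/\lambda$. Let $\pi_s$ be the centered Gaussian density of variance $\varsigma^2+e^{-2s}$, and put $F=\int_\R e^{-\vartheta s}\pi_s\,ds$. Since $\partial_s\pi_s=(y\pi_s)'+\varsigma^2\pi_s''$,
\begin{equation}\label{eq:F}
F+y_1F'+\varsigma^2F''=\vartheta F .
\end{equation}
Write $\bar y=|y_1|+h$. Splitting the integral at $e^{-s}=|y_1|+\varsigma$, we find $F(y_1)\gtrsim\bar y^{\vartheta-1}$ and $|F^{(l)}(y_1)|\lesssim\bar y^{\vartheta-1-l}$ for $l\le2$. Put $v_+=dy_1(v)$, $v_-=dy_2(v)$, and
\begin{gather*}
R=(v_+^2+\eta^2v_-^2)^{1/2},\qquad\varpi=\bigl(1+h^{-3/2}(y_1y_2)^2\bigr)^{-1},\qquad \chi_S=\chi_0(T^Ay_1)\chi_0(T^Ay_2),\\
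N_S'=h^{-5\vartheta/8}\eta\,\varpi RF(y_1),\qquad N_S=\chi_SN_S' .
\end{gather*}
For large $A$ the supports of the $\chi_S$ lie in the charts and are disjoint. We need three estimates.

\emph{The generator applied to $N_S'$.} We have $\cL v_+=\Lambda v_++y_1d\Lambda(v)$ and $\cL v_-=-\Lambda v_--y_2d\Lambda(v)$. Since $v_\psi=y_2v_++y_1v_-$, on the support of $\chi_S$ we have $|y_1||v|\lesssim|v_\psi|+T^{-A}R$. Also $\eta|v|\lesssim R$. Therefore
\[
\cL R-\lambda R\lesssim T^{-A}R+|v_\psi| .
\]
By~\eqref{eq:F}, $|\cG F-(\gamma_0/2-\lambda)F|\lesssim T^{-A}F$, and $h|\nabla F|\lesssim F$. Moreover $\cL\varpi=0$ and $h^l|\partial_x^l(\varpi R)|\lesssim T^{-A}\varpi R$ for $l=1,2$. Using $\eta F\lesssim T^Ah^\vartheta$, we obtain for large $A$
\begin{equation}\label{eq:one}
\cG N_S'-\gamma_0N_S'\lesssim T^Ah^{3\vartheta/8}N_0 .
\end{equation}

\emph{The cutoff.} On the support of $\nabla\chi_S$, one of $|y_1|,|y_2|$ is at least $T^{-A}/2$. In both cases $R\lesssim T^A(|v_\psi|+\bar y|v|)$, so
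\[
N_S'\lesssim T^{2A}h^{-5\vartheta/8}\varpi\,\bar y^{\vartheta}N_0 .
\]
Thus the terms of $h^2\Delta_xN_S$ that contain a derivative of $\chi_S$ are at most $h^{1/2}N_0$. The function $u\cdot\nabla\chi_S$ is $\lesssim1$, and it is positive only where $|y_2|\ge T^{-A}/2$. There $\bar y\le2T^A(|y_1y_2|+h)$, so $\varpi\bar y^\vartheta\le CT^Ah^{3\vartheta/4}$. Together with~\eqref{eq:one}, this gives
\begin{equation}\label{eq:two}
\cG N_S-\gamma_0N_S\lesssim T^{3A}h^{\vartheta/8}N_0 .
\end{equation}

\emph{The core.} Here $\chi_S=1$ and $\varpi\ge1/2$. The last assertion of Lemma~\ref{lem:morse} gives
\[
\mathsf s(v)=2\lambda\,\frac{v_+^2-v_-^2}{v_+^2+v_-^2}+O(T^{-4}).
\]
If $|v_+|\le|v_-|/T$, then~\eqref{eq:LH} shows that $\cL N_0\le CT^{-2}N_0$. Otherwise $R\gtrsim|v|$. Since $\bar y\lesssim D_\eta^{1/2}$ and $D_\eta\ge h$, we also have $F\gtrsim h^{\vartheta/2}D_\eta^{-1/2}$. Lemma~\ref{lem:H} then gives
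\begin{equation}\label{eq:three}
\cL N_0\lesssim\eta|v|D_\eta^{-1/2}\lesssim h^{\vartheta/8}N_S .
\end{equation}

Let $N=N_0+\sum_SN_S$, the sum being over strong saddles. For large $A'$, relations \eqref{eq:outside}, \eqref{eq:gain}, \eqref{eq:two} and~\eqref{eq:three} give $\cG N\le6\gamma_0N$ for $v\ne0$. By It\^o's formula, $\mathbf E|v_t|\le C_\eps e^{6\gamma_0t}|v_0|$.

If $p$ is an eigenvalue, the transpose of~\eqref{eq:eig} has a smooth solution $\mathsf y\ne0$. This means that $\cG(\mathsf y\cdot v)=(p+\eps k^2+ikw)\,\mathsf y\cdot v$. By the Feynman--Kac formula, $|\mathsf y(X_0)\cdot v_0|e^{t\Re p}\le\|\mathsf y\|_\infty\mathbf E|v_t|$. Hence $\Re p\le6\gamma_0$. \qed

\section{Proof of Theorem~\ref{thm:disp}}\label{sec:disp}

From now on we assume (A). In this section we state three lemmas and deduce the theorem from them.

Fix a saddle $S$, omit the subscript from $\lambda_S,q_S,Q_S,\mu_S$, and put $\xi=\psi/h$. On each loop choose a transversal, and let $t$ be the flow time from it. We use $(t,\xi)$ as coordinates on the two strips
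\[
|t|\le t_1+1,\quad|\xi|\le\Xi,\qquad\text{where }t_1=\delta T .
\]
Here $\Xi$ is a fixed power of $T$, chosen in Section~\ref{sec:layer}, and $\delta>0$ is a small constant, chosen in Section~\ref{sec:loop}. In these coordinates $u=\partial_t$ and $dx=h\,dt\,d\xi$. Accordingly we use the norms
\[
\|F\|=h^{-1/2}\|F\|_{L^2(\T^2)},\qquad\|F\|_l=\sum_{l'\le l}\|(h\nabla)^{l'}F\| .
\]

To prove that eigenvalues exist we need a source. Fix a nonzero function $\chi\ge0$ in $C_c^\infty((0,1)\times(-1,1))$. For $\theta\in\mathbb C$, let $f$ be the vector field $\theta e^{-ik\Theta}\chi(t,\xi)\partial_\xi$ on the second loop of one of the saddles. We consider smooth solutions of
\begin{equation}\label{eq:forced}
\cD v=Du\,v+f,\qquad\Re p\ge1/T,\qquad\Re p+\beta^2\le C,
\end{equation}
and put $\cN=\|v\|+|\theta|$. Near the loops of each saddle $S$ define
\begin{equation}\label{eq:phi}
V=V_S=\chi_0(\xi/\Xi)\,e^{ik\Theta}v,\qquad\phi=h^{-1}V\cdot\nabla\psi+2i\beta\,\alpha\times V-h\curl V .
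\end{equation}
These are defined up to constant factors of modulus one. We fix a branch of $\Theta$ near $S$, and on each strip we use its continuation in the direction of the flow.

\begin{lemma}\label{lem:layer}
We have $\|v\|\le\sum_S\|V_S\|+h\cN$, and $|q_S|\,\|V_S\|\lesssim\cN$ for every $S$.
\end{lemma}

Call $S$ \emph{dominant} if $\cN\le C(\|V_S\|+|\theta|)$, $|q_S|\lesssim1$, and the source, if present, is on a loop of $S$. Let $n_j$ and $\phi_j$ be the restrictions of $V\cdot\nabla t$ and $\phi$ to strip $j$. Their normalized values at the two ends are
\[
n_j^\pm(\xi)=e^{\pm qt_1}n_j(\pm t_1,\xi),\qquad\phi_j^\pm(\xi)=e^{\pm qt_1}\phi_j(\pm t_1,\xi).
\]
The field leaves the saddle as a very thin sheet and is smoothed along the loop. So we use a weak norm at the beginning of a loop and a strong norm at its end:
\begin{gather*}
\|F\|_*=\sup\Bigl\{\Bigl|\int FG\,d\xi\Bigr|:\ \|G^{(l)}\|_\infty\le T^l,\ l=0,1,2\Bigr\},\\
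\|F\|_\sharp=\|F\|_{L^1}+\|F\|_\infty+T^{-1}\|F'\|_\infty .
\end{gather*}
Let $\delta_0$ be the unit mass at $\xi=0$. Put $\nu=|\beta|+1/T$ and
\[
Y=\max_j\bigl(\|n_j^-\|_*+\nu^{-1}\|\phi_j^-\|_*\bigr)+\nu^{-1}|\theta| .
\]

\begin{lemma}\label{lem:loop}
If $S$ is dominant, then $\cN\lesssim Y$ and $\|n_j^+\|_\sharp+\nu^{-1}\|\phi_j^+\|_\sharp\le CY$. Suppose also that $\beta\to0$, that $\theta=0$ or $q\to0$, and that
\[
\|n_j^--\Phi_j\delta_0\|_*+\nu^{-1}\|\phi_j^-\|_*=o(Y)
\]
for some numbers $\Phi_j$. Then, with a constant $c_0>0$,
\[
\phi_j^+(0)=-i\beta\,\frac{\cH_j}{\sqrt{4\pi\Gamma_j}}\,\Phi_j+c_0\theta\,\mathbf 1_{\{j=2\}}+o(\nu Y).
\]
\end{lemma}

The sector at $S$ between the end of loop $j$ and the beginning of loop $j'$ is a quadrant in the coordinates $y$. In it,
\begin{equation}\label{eq:sector}
\sgn\xi=s_0(-1)^{j+j'},
\end{equation}
where $s_0=\pm1$ depends only on $S$.

\begin{lemma}\label{lem:saddle}
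Let $S$ be dominant and $\kappa=\beta\omega(S)$. There are real constants $\tau_{jj'}$ such that
\[
\bigl\|\phi_{j'}^--E\phi_j^+\bigr\|_*+\Bigl\|n_{j'}^--E\Bigl(n_j^++\frac{\phi_j^+}{\lambda\xi}\Bigr)\Bigr\|_*\le h^cY .
\]
Here $j$ depends on the sign of $\xi$ through~\eqref{eq:sector}, and
\[
E=e^{-ikZ_j-i\kappa\xi\sigma}\,e^{-Q-q\tau_{jj'}}\,|\xi|^{q/\lambda},\qquad\sigma=\frac{T-\log|\xi|}{\lambda}+\tau_{jj'}-2t_1 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
In case (a), let $v$ be an eigenfunction and $\theta=0$. Along a subsequence, one saddle $S$ maximizes $\|V_S\|$. It is dominant by Lemma~\ref{lem:layer}, and so $Y>0$. We have $\Xi^{\Re q/\lambda}\le e^{\Re Q/2}$ and $\int_0^1\xi^{\Re q/\lambda-1}d\xi\le\lambda T$. Lemmas~\ref{lem:loop} and~\ref{lem:saddle} therefore give $Y\le CTe^{-\Re Q/2}Y+o(Y)$. Thus
\begin{equation}\label{eq:range}
\Re Q\to\infty,\qquad\beta^2\le\Re q\le C\log T/T .
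\end{equation}

In case (b), fix $\varsigma\in(0,1)$. Suppose that along a subsequence the disc $|Q-Q_0|\le\varsigma$ contains no eigenvalue. For $Q$ in this disc, solve~\eqref{eq:forced} with $\theta=\beta$ and the source on a loop of $S$. By the Fredholm alternative, the solution exists and is holomorphic in $Q$. Here~\eqref{eq:range} holds and $q\to0$. By (A), every other saddle $S'$ has $|q_{S'}|\ge c|k|\ge h^{-1/2}$. So $S$ is dominant by Lemma~\ref{lem:layer}. The estimates below hold along any choice of points in the discs, and hence uniformly on the discs.

In both cases~\eqref{eq:range} gives $\nu\log T\to0$, and $|E|\le Ce^{-\Re Q}=o(1)$ for $|\xi|\le\Xi$. By Lemmas~\ref{lem:loop} and~\ref{lem:saddle}, $\|\phi_{j'}^-\|_*=o(\nu Y)$. The function $En_j^+$ is $o(Y)$ in $L^1$, and so is the restriction of $E\phi_j^+/\xi$ to $|\xi|\ge T^{-2}$. On $|\xi|<T^{-2}$, any $G$ from the definition of $\|\cdot\|_*$ satisfies
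\[
\bigl|G(\xi)e^{-i\kappa\xi\sigma}\phi_j^+(\xi)-G(0)\phi_j^+(0)\bigr|\le C\nu Y|\xi|\bigl(T+\bigl|\log|\xi|\bigr|\bigr),
\]
and this difference contributes $o(Y)$. Since $\Re q>0$,
\[
\int_0^{T^{-2}}e^{-q\tau_{jj'}}\xi^{q/\lambda}\frac{d\xi}{\lambda\xi}=\frac{e^{-q(\tau_{jj'}+2\lambda^{-1}\log T)}}{q}=\frac1q+O(\log T).
\]
Consequently,
\[
\bigl\|n_{j'}^--(-1)^{j'}\Psi\delta_0\bigr\|_*=o(Y),\qquad\Psi=\frac{s_0e^{-Q}}{q}\sum_j(-1)^je^{-ikZ_j}\phi_j^+(0).
\]
Let $\Phi=\int n_2^-d\xi$. Then $\Phi=\Psi+o(Y)$ and $Y\le C(|\Phi|+|\theta|/\nu)$. Lemma~\ref{lem:loop} with $\Phi_j=(-1)^j\Phi$ yields
\begin{equation}\label{eq:scalar}
\Phi=\frac{s_0e^{-Q}}{q}\Bigl(-i\beta\mu(k)\Phi+c_0e^{-ikZ_2}\theta+o(\nu Y)\Bigr)+o(Y).
\end{equation}

In case (a) we have $0<Y\le C|\Phi|$. So~\eqref{eq:scalar} gives $(1+o(1))|qe^Q|\le|\beta\mu(k)|+o(\nu)$. Since $|qe^Q|\ge1/T$, assertion (a) follows.

In case (b) we have $-is_0\beta\mu(k)e^{-Q}/q=Q_0e^{Q_0}/(Qe^Q)=e^{Q_0-Q}+o(1)$, and~\eqref{eq:scalar} becomes
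\[
(1-e^{Q_0-Q})\,\Phi=ic_0e^{-ikZ_2}\mu(k)^{-1}e^{Q_0-Q}+o(1+|\Phi|).
\]
So $\Phi$ is bounded on the circle $|Q-Q_0|=\varsigma$, uniformly in $\eps$. It is holomorphic in $Q$, hence also bounded at $Q_0$. But at $Q_0$ the equation says that $c_0/|\mu(k)|\to0$, which is false. Thus the disc contains an eigenvalue for all small $\eps$. Since $\varsigma$ is arbitrary, (b) follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:layer}}\label{sec:layer}

We begin with energy estimates. We have $\Re\langle\cD F,F\rangle\ge T^{-1}\|F\|^2+\|h\nabla F\|^2$. Since $\beta$ is bounded, the commutator of $\cD$ with $l$ factors $h\partial_i$ is bounded from $\|\cdot\|_l$ to $\|\cdot\|$. Hence, uniformly in $\Im p$,
\begin{equation}\label{eq:energy}
\|F\|_{l+1}\le C_l\bigl(\|F\|_l+\|\cD F\|_l\bigr),\qquad\|F\|_{l+1}\le C_lT\|\cD F\|_l .
\end{equation}
The first inequality gives $\|v\|_l\le C_l\cN$ for all $l$.

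Next we localize $v$ by an exponential weight. Fix a small $c_1>0$. Let $\mathfrak d=|\psi-\psi(S)|$ on the component of $\{|\psi-\psi(S)|<c_1\}$ that contains a saddle $S$, and let $\mathfrak d=c_1$ elsewhere. This is a Lipschitz first integral of $u$. Take $\eta$ and $H$ from Section~\ref{sec:universal}, and extend $H$ to a Hermitian form. For large $A$, Lemma~\ref{lem:H} gives
\[
\cL H\le T^{-2}H\ \text{ on }\{\mathfrak d\ge\eta T^A\},\qquad\cL H\lesssim H\ \text{ everywhere}.
\]
Indeed, part (b) applies where $|u|\ge h^{2/5}$, and also near saddles, where $D_\eta\gtrsim\mathfrak d$. Part (c) applies at the remaining points, which are near extrema.

Pair~\eqref{eq:forced} with $e^{2\mathfrak d/\eta}v$ in the form $H$, integrate, and take real parts. Transport and stretching contribute $-\frac12\cL H$. By Lemma~\ref{lem:H}(a) and the Cauchy--Schwarz inequality, diffusion contributes at least $-T^Ch^2\eta^{-2}H\ge-T^{-2}H$. The weight is bounded on the support of $f$. Therefore
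\[
\frac1{2T}\int e^{2\mathfrak d/\eta}H(v)\,\frac{dx}h\lesssim e^{2T^A}\cN^2 .
\]
It follows that $\|v\mathbf 1_{\{\mathfrak d\ge2\eta T^A\}}\|$ is $O(h^N\cN)$ for every $N$. By interpolation with the bounds on $\|v\|_l$, the same holds for all derivatives of $v$ on $\{\mathfrak d\ge4\eta T^A\}$. We take $\Xi=T^{2A+1}$. This proves the first claim of the lemma. It also shows that the cutoff in~\eqref{eq:phi} creates only errors $O(h^N\cN)$ in every norm $\|\cdot\|_l$. We omit these errors below.

By Lemma~\ref{lem:nf}, $\tD V=Du\,V+\tilde f$, where $\tilde f$ is $\theta\chi\partial_\xi$ or $0$, and
\begin{gather*}
\tD=e^{ik\Theta}\cD e^{-ik\Theta}=P+\tilde u\cdot\nabla-h^2\Delta,\qquad\tilde u=u+2i\beta h\alpha,\\
P=p+\beta^2(1+|\alpha|^2)+i\beta\omega\xi+i\beta h\dv\alpha .
\end{gather*}
The estimates~\eqref{eq:energy} hold for $\tD$ too, because $h\nabla(k\Theta)=\beta\alpha$.

Write $\cO(V)$ for any linear combination of components of $V$ and $h\nabla V$ with coefficients of the form $b_0+\xi b_1$, where $b_0,b_1$ are bounded in $C^\infty$. Put $\varrho=\dv V$ and $\dot\alpha=(u\cdot\nabla)\alpha$. The next lemma expresses $V$ through two scalars, neither of which is stretched by the flow.

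\begin{lemma}\label{lem:id}
Let $\phi[\tilde f]$ be the expression for $\phi$ in~\eqref{eq:phi} with $\tilde f$ in place of $V$. Then
\begin{align}
PV&=h(\nabla\phi)^\perp-\varrho\tilde u+h^2\nabla\varrho+h\,\cO(V)+\tilde f,\label{eq:I}\\
\tD\varrho&=-i\beta\omega\phi+\cO(V)+\dv\tilde f,\label{eq:II}\\
\tD\phi&=-i\beta\bigl(\omega\,u\cdot V-2\dot\alpha\times V\bigr)-h\varrho\Delta\psi+h\,\cO(V)+\phi[\tilde f].\label{eq:III}
\end{align}
\end{lemma}

\begin{proof}
We have $\phi=h^{-1}\tilde u\times V-h\curl V$. So~\eqref{eq:I} follows from
\begin{gather*}
\bigl(\nabla(\tilde u\times V)\bigr)^\perp=D\tilde u\,V-(\tilde u\cdot\nabla)V+\varrho\tilde u-V\dv\tilde u,\\
\Delta V=\nabla\varrho-(\nabla\curl V)^\perp .
\end{gather*}
The divergence of the equation for $V$ is $\tD\varrho=-V\cdot\nabla P-2i\beta h\tr(D\alpha\,DV)+\dv\tilde f$. Since $V\cdot\nabla P=i\beta\omega\phi+\cO(V)$, this is~\eqref{eq:II}. Finally, up to $h\,\cO(V)$ and source terms, the product rule gives
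\begin{align*}
\tD(h^{-1}V\cdot\nabla\psi)&=2i\beta\,\alpha\cdot\psi''V-2h\tr(\psi''DV),\\
\tD(\alpha\times V)&=-\alpha\cdot\psi''V+\dot\alpha\times V,\\
\tD(h\curl V)&=i\beta\omega\,u\cdot V-2h\tr(\psi''DV)+h\varrho\Delta\psi .
\end{align*}
Combining these with the weights $1$, $2i\beta$, $-1$, we obtain~\eqref{eq:III}.
\end{proof}

In every norm $\|\cdot\|_l$, a nonzero source satisfies $\tilde f=O(h|\theta|)$, $\dv\tilde f=O(|\theta|)$ and $\phi[\tilde f]=\theta\chi+O(h|\theta|)$. By \eqref{eq:energy}, \eqref{eq:II} and~\eqref{eq:III}, $\|\varrho\|_l\lesssim\|\phi\|_l+\cN$ and $\|\phi\|_l\lesssim h\|\varrho\|_l+\cN$. Thus
\begin{equation}\label{eq:apriori}
\|V\|_l+\|\phi\|_l+\|\varrho\|_l+h^{-1}\|V\cdot\nabla\psi\|_l\lesssim\cN .
\end{equation}
Now~\eqref{eq:I} gives $\|PV\|\lesssim\cN$. Since $|P-q_S|\lesssim1$ on the support of $V$, Lemma~\ref{lem:layer} is proved. \qed

\medskip
We record two more estimates for a dominant saddle. First, $|P|\lesssim1$, so the equations for $V,\phi,\varrho$ give
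\begin{equation}\label{eq:along}
\|u\cdot\nabla V\|_l+\|u\cdot\nabla\phi\|_l+\|u\cdot\nabla\varrho\|_l\lesssim\cN .
\end{equation}
In particular, the restrictions of $V,\phi,\varrho,h\nabla\phi,h\nabla\varrho$ to the curves $t=\pm t_1$ are $\lesssim\cN$ in $L^2(d\xi)$.

Second, $|\dot\alpha|\le C|u|$, so~\eqref{eq:III} gives $\|\phi\|_1\lesssim\||u|V\|+|\theta|+h\cN$. Since $|P|\ge1/T$, it follows from~\eqref{eq:I} that, uniformly in $\rho>0$,
\[
\|V\mathbf 1_{\{|u|\le\rho\}}\|\lesssim\|V\mathbf 1_{\{|u|>\rho\}}\|+|\theta|+(\rho+h)\cN .
\]
Taking $\rho=T^{-C_1}$ with $C_1$ large, we obtain
\begin{equation}\label{eq:control}
\cN\lesssim\|V\mathbf 1_{\{|u|>T^{-C_1}\}}\|+|\theta| .
\end{equation}

\section{Proof of Lemma~\ref{lem:loop}}\label{sec:loop}

Derivatives of the flow grow at most exponentially in time, and the map $(t,\psi)\mapsto x$ preserves area. So on the strips the derivatives of this map and of its inverse, up to any fixed order, are at most $h^{-C\delta}$. In particular, the point $(t,\xi)$ is within $h^{1-C\delta}$ of the point $(t,0)$ on the loop. Only finitely many derivatives will be used. We choose $\delta$ so small that $\lambda\delta$ and all the exponents $C\delta$ that occur are less than $1/10$.

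Fix a loop and omit the index $j$. Let $\nabla\psi(t),\alpha(t),\omega(t)$ denote values on the loop, and let $a(t)=|\nabla\psi(t)|^2$. This function is comparable to $e^{-2\lambda|t|}$. Put
\begin{gather*}
\cD_0=\partial_t+p+\beta^2+i\beta\omega(t)\xi-\bigl(\nabla\psi(t)\,\partial_\xi-i\beta\alpha(t)\bigr)^2,\\
\mathfrak h(t)=\omega(t)a(t)+2\dot\alpha(t)\cdot\nabla\psi(t).
\end{gather*}
We claim that
\begin{equation}\label{eq:edge}
\cD_0n=\mathcal R_1,\qquad\cD_0\phi=-i\beta\,\mathfrak h\,n+\theta\chi\mathbf 1_{\{j=2\}}+\mathcal R_2,
\end{equation}
where $\mathcal R_1,\mathcal R_2$ have norm at most $h^{3/4}\cN$ in $L^2_tH^2_\xi$.

Indeed, $u\cdot\nabla t=1$ implies that the stretching terms cancel in $\tD(V\cdot\nabla t)$, and $\tilde f\cdot\nabla t=0$. What remains is $h$ times a combination of $V$ and $h\nabla V$, with derivatives of $t$ in the coefficients. For $\phi$ we substitute $V=nu+(V\cdot\nabla\psi)\partial_\psi$ in~\eqref{eq:III}, and use~\eqref{eq:apriori} and $\dot\alpha\times u=-\dot\alpha\cdot\nabla\psi$. To replace $\tD$ by $\cD_0$, note that
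\begin{align*}
h\nabla F&=F_\xi\nabla\psi+hF_t\nabla t,\\
h^2\Delta F&=|u|^2F_{\xi\xi}+2h\,\nabla\psi\cdot\nabla t\,F_{t\xi}+h^2|\nabla t|^2F_{tt}+h\Delta\psi\,F_\xi+h^2\Delta t\,F_t,
\end{align*}
and that $hF_{tt}=u\cdot h\nabla F_t$. By~\eqref{eq:apriori} and~\eqref{eq:along}, all terms but the first in each line are $\lesssim h^{1-C\delta}\cN$. So is the error made by evaluating the coefficients on the loop. This proves~\eqref{eq:edge}.

Next we identify the integral of $\mathfrak h$. On the loop, $w=u\cdot\alpha$ and $\nabla w=\omega\nabla\psi+Du^\top\alpha+\dot\alpha$, because $D\alpha$ is symmetric. Also $Du\,\nabla\psi=u\,\Delta\psi-\psi''u$ and $\psi''u=\frac d{dt}\nabla\psi$. Hence
\begin{equation}\label{eq:hel}
\nabla\psi\cdot\nabla w-w\Delta\psi=\mathfrak h-\frac d{dt}(\alpha\cdot\nabla\psi),\qquad\text{so}\qquad\int_\R\mathfrak h\,dt=\cH .
\end{equation}

The propagator $K(t,t')$ of $\cD_0$ is explicit. Let $\Omega(t)=\int_0^t\omega$. For $s\in\R$, the equation $\cD_0F=0$ has the solution
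\[
e^{i(s-\beta\Omega(t))\xi}\exp\Bigl(-(p+\beta^2)(t-t')-\int_{t'}^t\bigl|(s-\beta\Omega)\nabla\psi-\beta\alpha\bigr|^2\Bigr).
\]
Thus $K$ is a Fourier multiplier bounded by $1$, composed with two multiplications by exponentials of frequency $O(T)$. In particular it has norm $\lesssim1$ on $H^2$. The integral in the exponent equals $\mathcal A(s-\beta\bar s)^2+\beta^2I$, where
\[
\mathcal A=\int_{t'}^ta,\qquad\bar s=\frac1{\mathcal A}\int_{t'}^t(\Omega a+\alpha\cdot\nabla\psi),\qquad I=\int_{t'}^t|\Omega\nabla\psi+\alpha|^2-\mathcal A\bar s^2 .
\]
Since $a$ is comparable to $e^{-2\lambda|t|}$, we have $\int_{t'}^t(|\Omega|a+\sqrt a)\le C\sqrt{\mathcal A}$. So $\mathcal A\bar s^2\le C$ and $I=|\alpha_S|^2(t-t')+O(1)$. Fourier inversion shows that the kernel of $K(t,t')$ is
\begin{equation}\label{eq:K}
\frac{e^{-q(t-t')+O(\beta^2)}}{\sqrt{4\pi\mathcal A}}\exp\Bigl(-\frac{(\xi-\xi')^2}{4\mathcal A}+i\beta\bigl(\bar s-\Omega(t)\bigr)\xi-i\beta\bigl(\bar s-\Omega(t')\bigr)\xi'\Bigr),
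\end{equation}
where the term $O(\beta^2)$ does not depend on $\xi,\xi'$.

We apply Duhamel's formula to~\eqref{eq:edge}. For $|t|\le t_1$, and up to errors of at most $h^{1/2}\cN$ in $H^2_\xi$,
\begin{align}
n(t)&=e^{qt_1}K(t,-t_1)\,n^-,\label{eq:dn}\\
\phi^+&=e^{2qt_1}K(t_1,-t_1)\Bigl(\phi^--i\beta\,n^-\!\int_{-t_1}^{t_1}\!\mathfrak h\Bigr)+\theta\mathbf 1_{\{j=2\}}e^{qt_1}\!\int_0^1\!K(t_1,t')\chi(t')\,dt' .\label{eq:dphi}
\end{align}
Here we used that $|e^{qt_1}|\le h^{-C\delta}$.

The part of the support of $V$ where $|u|>T^{-C_1}$ is covered by the parts $|t|\le C\log T$ of the strips. For such $t$ and $t'=-t_1$ we have $\mathcal A^{-1}\lesssim1$ and $|e^{-qt}|\lesssim1$. So~\eqref{eq:K} and~\eqref{eq:dn} give $|n|\lesssim Y+h^{1/2}\cN$ there. By~\eqref{eq:control} and~\eqref{eq:apriori}, $\cN\lesssim Y$.

For $t=t_1$ and $t'\le1$ we have $c\le\mathcal A\le C$. Each derivative of~\eqref{eq:K} in $\xi$ or $\xi'$ then costs at most a factor $CT$, with a Gaussian bound preserved. So $e^{2qt_1}K(t_1,-t_1)$ is bounded from $\|\cdot\|_*$ to $\|\cdot\|_\sharp$, uniformly in $h$, and the source term in~\eqref{eq:dphi} is $O(|\theta|)$ in $\|\cdot\|_\sharp$. The functions $n^+,\phi^+$ vanish for $|\xi|>\Xi$, so their stated bounds follow.

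Finally, suppose $\beta\to0$. Then the kernel of $e^{2qt_1}K(t_1,-t_1)$ at $\xi=\xi'=0$ tends to $(4\pi\Gamma)^{-1/2}$. If also $q\to0$, the source term on the second loop at $\xi=0$ is $\theta(c_0+o(1))$, where
\[
c_0=\iint\frac{e^{-\xi'^2/4\mathcal A}}{\sqrt{4\pi\mathcal A}}\,\chi(t',\xi')\,dt'd\xi'>0,\qquad\mathcal A=\int_{t'}^\infty a .
\]
Together with~\eqref{eq:hel} and~\eqref{eq:dphi}, this proves the last claim. \qed

\section{Proof of Lemma~\ref{lem:saddle}}\label{sec:saddle}

Put $r=e^{-\lambda t_1}=h^{\lambda\delta}$ and $P_0=q+i\kappa\xi$. We use the coordinates of Lemma~\ref{lem:nf} and the branch of $\Theta$ fixed near $S$. For $F=n,\phi,\varrho$, let $F^{\rm in}$ be the restriction to the curve $t=t_1$ of loop $j$, and let $F^{\rm out}$ be the restriction to the curve $t=-t_1$ of loop $j'$. For $F=n,\phi$ this means
\begin{equation}\label{eq:conv}
F^{\rm in}=e^{-ikZ_j-qt_1}F_j^+,\qquad F^{\rm out}=e^{qt_1}F_{j'}^- .
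\end{equation}

Consider the part $\Sigma$ of the sector that lies between these two curves and has $r^{1/2}/2\le|\xi|\le\Xi$. On $\Sigma$ we have $|y|\le Cr$ and $|P-P_0|+|h\nabla P|\lesssim r$. The measure of $\Sigma$ with respect to $dx/h$ is $\lesssim1$, and all integrals over $\Sigma$ refer to this measure.

On the axes the normal form is linear. So there are constants $b_{j'},b_j'$ such that $\log|y_1|=-\lambda t_1+b_{j'}+O(h^{1/2})$ on the outgoing curve and $\log|y_2|=-\lambda t_1+b'_j+O(h^{1/2})$ on the incoming one. Set $\tau_{jj'}=(b_{j'}+b'_j)/\lambda$ and
\[
s=t_1+\lambda^{-1}(\log|y_1|-b_{j'}).
\]
Since $y_1y_2=h\xi$, we have $s=0$ on the outgoing curve and $s=-\sigma$ on the incoming one, up to $O(h^{1/2})$. The resonant terms barely affect this clock: on $\Sigma$,
\[
u\cdot\nabla s=1+O(h\Xi),\qquad h|\nabla s|\le C|y_2|/|\xi|\le Cr^{1/2},\qquad h|\nabla\xi|\le Cr .
\]

Let $\|G\|_{C^1}\le1$, $G_r=(1-\chi_0(\xi/r^{1/2}))G$ and $\mathsf G=G_r(\xi)e^{P_0s}$. On $\Sigma$,
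\[
|\mathsf G|\le C,\qquad|h\nabla\mathsf G|\lesssim r^{1/2},\qquad|(u\cdot\nabla-P_0)\mathsf G|\lesssim h .
\]
We write $\approx$ for equality up to $h^cY$. Recall that $\cN\lesssim Y$. Let $b$ be a coefficient with $|b|\lesssim1$ and $|h\nabla b|\lesssim r$ on $\Sigma$. Integration by parts, \eqref{eq:apriori} and the bounds on restrictions after~\eqref{eq:along} give
\begin{equation}\label{eq:weak}
\int_\Sigma b\,(h\partial_iF)\,\mathsf G\approx0\qquad\text{for }F=V,\phi,\varrho,h\nabla\phi,h\nabla\varrho .
\end{equation}
The boundary terms are small because they contain the factor $h|\nabla t|\le h^{1-C\delta}$. By~\eqref{eq:I} and $|u|\le Cr$, it follows that $\int_\Sigma bV\mathsf G\approx0$. Hence $\int_\Sigma\cO(V)\mathsf G\approx0$. The same holds with $s\mathsf G$ in place of $\mathsf G$.

By~\eqref{eq:weak}, we may replace $\tD$ by $P_0+u\cdot\nabla$ in the following integrals. For $F=\phi,\varrho$ the divergence theorem then gives
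\begin{align*}
\int_\Sigma(\tD F)\,\mathsf G&\approx\int\bigl(F^{\rm out}-e^{-P_0\sigma}F^{\rm in}\bigr)G_r\,d\xi,\\
\int_\Sigma(\tD F)\,s\mathsf G&\approx\int\sigma e^{-P_0\sigma}F^{\rm in}G_r\,d\xi-\int_\Sigma F\mathsf G .
\end{align*}
For $F=\phi$, both left sides are $\lesssim r\cN$ by~\eqref{eq:III}. For $F=\varrho$, the first left side is $\approx-i\kappa\int_\Sigma\phi\mathsf G$ by~\eqref{eq:II}, and this integral is given by the second formula for $\phi$. Since $|e^{-P_0\sigma}|\le1$, replacing $G_r$ by $G$ in the integrals over $\xi$ costs $\lesssim r^{1/4}\cN$, by the Cauchy--Schwarz inequality. We add the two sectors adjacent to the beginning of loop $j'$. In the dual norm of $C^1(\R)$, the result is
\begin{equation}\label{eq:transport}
\phi^{\rm out}\approx e^{-P_0\sigma}\phi^{\rm in},\qquad\varrho^{\rm out}\approx e^{-P_0\sigma}\bigl(\varrho^{\rm in}-i\kappa\sigma\phi^{\rm in}\bigr).
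\end{equation}

It remains to recover $n$. The product of~\eqref{eq:I} with $\nabla t$ gives $Pn\approx\phi_\xi-\varrho$ in $L^2(d\xi)$ on each of the curves. There $P-P_0$ and its derivative in $\xi$ are $\lesssim r$. Moving the derivative of $\phi^{\rm out}$ onto the test function, we get
\[
n^{\rm out}\approx P_0^{-1}\bigl(\phi^{\rm out}_\xi-\varrho^{\rm out}\bigr)
\]
in the dual norm of $C^1$. By Lemma~\ref{lem:loop}, $\|n^{\rm in}\|_{L^2}\le CY$, so $P_0n^{\rm in}\approx\phi^{\rm in}_\xi-\varrho^{\rm in}$ in $L^2$.

The function $e^{-P_0\sigma}\phi^{\rm in}$ vanishes at $\xi=0$, because $\Re q>0$. So it is absolutely continuous on $\R$, even though $j$ changes at $0$. Its derivative is
\[
e^{-P_0\sigma}\Bigl(\phi^{\rm in}_\xi-i\kappa\sigma\phi^{\rm in}+\frac{P_0\phi^{\rm in}}{\lambda\xi}\Bigr).
\]
We differentiate the first relation in~\eqref{eq:transport}, subtract the second, and divide by $P_0$. The terms containing $\kappa\sigma$ cancel, and $\|P_0^{-1}\|_{C^2}\lesssim1$. So, in the dual norm of $C^2$,
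\[
n^{\rm out}\approx e^{-P_0\sigma}\Bigl(n^{\rm in}+\frac{\phi^{\rm in}}{\lambda\xi}\Bigr).
\]
The norm $\|\cdot\|_*$ is at most $CT^2$ times this dual norm. Finally, $E=e^{-ikZ_j-2qt_1-P_0\sigma}$ and $|e^{-qt_1}|\le1$. The lemma now follows from~\eqref{eq:conv} and~\eqref{eq:transport}. \qed

\end{document}
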